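\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathsf G}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\begin{document}

\title[Chern numbers of negatively curved manifolds]{Chern numbers of negatively curved manifolds with prescribed fundamental group}
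\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the closure of the set of ratios $c_1^n/c_1^{n-2}c_2$ of compact K\"ahler manifolds with negative holomorphic bisectional curvature and prescribed fundamental group, in dimensions $2\le n\le 6$. For every projective group it is the whole interval $[1,2(n+1)/n]$. In particular, the slopes of simply connected surfaces with ample cotangent bundle are dense in $[1,3]$. The examples are built from Eisenstein ball quotients, whose Albanese maps we control by means of theta functions.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{The Miyaoka--Yau inequality}
Let $X$ be a complex projective manifold of dimension $n\ge2$ with ample canonical bundle, and set
\[\rho(X):=\frac{c_1(X)^n}{c_1(X)^{n-2}\cdot c_2(X)}.\]
The Chern--Weil formula for the K\"ahler--Einstein metric gives $\rho(X)\le 2(n+1)/n$, with equality exactly when $X$ is a quotient of the ball \cite{Yau}; see \cite{Miy} for surfaces. If the cotangent bundle $\Omega_X$ is ample, one also has $\rho(X)>1$ by \cite{FL}. This is the case when $X$ carries a K\"ahler metric with negative holomorphic bisectional curvature. Such manifolds will be called \emph{negatively curved}.

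The geography problem asks which values of $\rho$ occur in a given class of manifolds. For surfaces, Sommese \cite{Som} showed that $c_1^2/c_2$ takes a dense set of values up to $3$. The simply connected case stayed open for thirty more years, until Roulleau and Urz\'ua \cite{RU} proved density in $[2,3]$. Troncoso and Urz\'ua \cite{TU} then obtained density in $[1,3]$ with any \emph{projective group}, that is, the fundamental group of any projective manifold.

\subsection*{Negative curvature and the fundamental group}
The surfaces of \cite{RU} are resolutions of singular cyclic covers. They contain rational curves, so their cotangent bundle is not even nef. Simply connected manifolds with ample cotangent bundle have come from a different source, namely complete intersections \cite{Deb,BD,Xie}. The same is true of the first simply connected negatively curved manifolds, found by Mohsen \cite{Moh}. A canonically polarized complete intersection in projective space satisfies $\rho<2$.

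One may therefore ask whether negative curvature and simple connectedness, taken together, improve the Miyaoka--Yau inequality. We show that they do not, up to dimension six, and we solve the corresponding density problem.

\begin{thma}
Let $2\le n\le6$ and let $\GG$ be a projective group, for instance the trivial group. Consider the negatively curved projective manifolds $X$ of dimension $n$ with $\pi_1(X)\simeq\GG$.
\begin{enumerate}
\item[$\bullet$] The closure of the set of their ratios $\rho(X)$ is the interval $[1,2(n+1)/n]$.
\item[$\bullet$] There is a sequence of such manifolds along which every ratio of two Chern numbers converges to its value on compact ball quotients.
\end{enumerate}
\end{thma}

As far as we know, this is new already for simply connected surfaces with ample cotangent bundle. We do not prove the theorem for $n\ge7$. The bound on $n$ enters through a single arithmetic statement, cf.\ Remark \ref{rem:dim}.

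\subsection*{Ball quotients and rotations}
We start from a manifold $Z$ immersed in an abelian variety and acted on by a finite group. We realize a large abelian cover of $Z$ as the general fibre of an isotrivial family over $\PP^1$, whose special fibres make the fundamental group finite. This family carries a very ample class which is negligible on the general fibre. A complete intersection in the product of the family with one of Mohsen's manifolds $S$ then has nearly the Chern ratios of $Z$, and it is negatively curved as soon as it is immersed in $S$.

The difficulty is to obtain an immersion along the special fibres. For this the group must be generated by automorphisms which interact with the Albanese map in the simplest possible way. We call them \emph{rotations}, cf.\ Definition \ref{def:rot}. Our second result shows that ball quotients provide enough of them.

\begin{thmb}
Let $2\le n\le 6$. There is a sequence of smooth toroidal compactifications $Z_i$ of $n$-dimensional ball quotients, with actions of finite groups $G_i$, such that $\Omega_{Z_i}$ is globally generated, $(Z_i,G_i)$ is generated by rotations, and the ratios of Chern numbers of $Z_i$ converge to those of compact ball quotients.
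\end{thmb}

The $1$-forms that we use are the theta series of Kazhdan and Shimura \cite{Kaz,Shi}. Albanese maps of toroidal compactifications were studied in \cite{Eys,LP}. The additional point here is that a tangent vector, seen in the Weil representation of a high level, has no symmetry of the relevant type other than the geometric ones.

\subsection*{Organization of the paper}
\begin{itemize}
\item[$\bullet$] \S\ref{sec:gen}: The unitary group of the Eisenstein lattice of signature $(n,1)$ is shown to be generated by reflections in points.
\item[$\bullet$] \S\ref{sec:con}: Rotations are defined, and negatively curved manifolds are constructed from them in any dimension.
\item[$\bullet$] \S\ref{sec:ball}: Theta forms are studied up to the toroidal boundary, and Theorem B is proved.
\item[$\bullet$] \S\ref{sec:end}: Theorem A is deduced, with a consequence for K\"ahler--Einstein metrics.
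\end{itemize}

\section{Generation by point reflections}\label{sec:gen}

Let $\om=e^{2\pi i/3}$, $\OO=\Z[\om]$ and $\theta=\om-\bar\om=\sqrt{-3}$. Let $L=\OO^{n+1}$, $n\ge2$, with the Hermitian form $\mathrm{diag}(1,\dots,1,-1)$, linear in the first variable. The group $\Gamma=U(L)$ acts on the ball $\B$ of negative lines in $L_\R=\C^{n+1}$.

The reflection in a primitive vector $r$ of norm $\nu=\la r,r\ra\ne0$, with eigenvalue $\xi\in\OO^*\setminus\{1\}$, is
\[x\longmapsto x+(\xi-1)\la x,r\ra\, r/\nu .\]
As $L$ is unimodular, it belongs to $\Gamma$ if and only if $\nu$ divides $\xi-1$, which forces $\nu\in\{\pm1,\pm2\}$. If moreover $\nu<0$, we call it a \emph{point reflection}. It fixes one point of $\B$, its \emph{centre}, and acts on the tangent space there by $\xi^{-1}$.

The trace $\OO\to\Z$ is onto. Hence every primitive isotropic vector $e$ fits in a decomposition
\begin{equation}\label{eq:dec}
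L=(\OO e\oplus\OO f)\perp\Lambda,\qquad \la e,f\ra=1,\quad\la f,f\ra=0,
\end{equation}
with $\Lambda$ unimodular and positive definite. We write $(a,v,b)$ for $ae+v+bf$. The \emph{translations} at $e$ are the isometries
\[e\mapsto e,\qquad v\mapsto v-\la v,\lambda\ra e,\qquad f\mapsto f+\lambda+ce,\]
where $\lambda\in\Lambda$, $c\in\OO$ and $c+\bar c=-\la\lambda,\lambda\ra$. The \emph{central} ones have $\lambda=0$ and $c\in\theta\Z$.

The next proof follows the height reduction method of Allcock \cite{All}, who worked with reflections in positive vectors.

\begin{prop}\label{prop:gen}
For $2\le n\le6$, the group $\Gamma$ is generated by point reflections.
\end{prop}

\begin{proof}
Let $N$ be the normal subgroup that they generate, and fix a decomposition \eqref{eq:dec}. The point reflection in $e-f$ exchanges $e$ and $f$. Composing it with the point reflection in $e+\om f$ of eigenvalue $1+\om$, we get an element $p\in N$ which is the identity on $\Lambda$ and satisfies
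\[p(e)=-\om e,\qquad p(f)=-\om f+(1-\om^2)e.\]
The commutator of $p$ with a translation of vector $\lambda$ is a translation of vector $(-\bar\om-1)\lambda=\om\lambda$. Commutators of translations give all central translations, since $\Lambda$ is unimodular and nonzero. So $N$ contains all translations. Using $p$ again, it contains the maps which are a unit scalar on $\OO e\oplus\OO f$ and the identity on $\Lambda$.

Consequently $N$ contains the reflections in any vector of norm $1$ or $2$ which lies in a unimodular plane containing an isotropic vector. Indeed, such a reflection is the product of a scalar on the plane and a point reflection.

From now on we take $\Lambda=\OO^{n-1}$, with standard basis $(u_j)$, and we set $r=e+\om f$. The last remark applies to $u_j\in\OO u_j+\OO r$ and to $u_j-u_l\in\OO(u_j-u_l)+\OO(u_j+r)$. Thus $N$ contains the monomial group $U(\Lambda)$, hence the stabilizer of $\OO e$. It remains to show that every primitive isotropic vector lies in $Ne$.

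The isotropic vectors $(a,v,1)$ are translates of $f$, so they lie in $Ne$. It follows that an isotropic vector lies in $Ne$ as soon as its product with some element of $Ne$ is a unit.

We claim that $Ne$ also contains the isotropic vectors $(a,v,\theta)$ such that exactly three coordinates of $v$ are nonzero modulo $\theta$. Up to the stabilizer of $e$, such a vector is $(j-\om,u_1+u_2+u_3,\theta)$ with $j\in\{-1,0,1\}$. For $j=-1,0$, its product with $f$ is a unit. For $j=1$, its product with the isotropic vector $(\bar\om,-\om u_1,1)$ is $-\om$. The claim follows.

Next we check that for every $w\in\C^{n-1}$ there is $y\in\theta^{-1}\OO^{n-1}$, with exactly $0$ or $3$ coordinates outside $\OO$, such that $|w-y|^2<1$. The squared covering radii of $\theta^{-1}\OO$ and $\OO$ are $1/9$ and $1/3$. Start from a point of $\theta^{-1}\OO^{n-1}$ nearest to $w$, with as few coordinates outside $\OO$ as possible, say $j$ of them. Recall that $n-1\le5$.
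\begin{itemize}
\item[$\cdot$] If $j\in\{0,1,3,4\}$, or if $j=2<n-1$, it suffices to move at most one coordinate to another coset of $\OO$. The squared distance is then at most $4/9+1/3$.
\item[$\cdot$] If $j=2=n-1$, we move both coordinates and get at most $2/3$.
\item[$\cdot$] If $j=5$, no coordinate of $w$ is a deep hole of $\theta^{-1}\OO$, because a deep hole has a nearest point in $\OO$. Moving two coordinates gives strictly less than $3/9+2/3$.
\end{itemize}

Now let $x=(a,v,b)$ be primitive and isotropic, with $|b|=|\la x,e\ra|$ minimal in its $N$-orbit, and suppose that $b\ne0$. For $x'=(a',v',b')$ isotropic with $b'\neq0$,
\[\mathrm{Re}\,\frac{\la x,x'\ra}{b\,\overline{b'}}=-\frac12\Big|\frac vb-\frac{v'}{b'}\Big|^2 .\]
Choose $y$ as above for $w=v/b$. Take $b'=1$ if $y\in\Lambda$ and $b'=\theta$ otherwise, and set $v'=b'y$. The admissible values of $a'/b'$ form a coset of $\theta\Z$, respectively $\theta^{-1}\Z$, and all of them give $x'\in Ne$. So we may arrange that the imaginary part of the quotient above is at most $\sqrt3/2$, respectively $1/(2\sqrt3)$, in absolute value. Then $|\la x,x'\ra|^2/|b|^2$ is strictly less than $\frac14+\frac34$, respectively $3(\frac14+\frac1{12})$. This contradicts minimality. Hence $b=0$ and $x\in\OO^*e\subset Ne$.
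\end{proof}

\section{Negatively curved manifolds from rotations}\label{sec:con}

\subsection{Generalities}
Let $Z$ be a projective manifold of dimension $n\ge2$ such that $\Omega_Z$ is globally generated. Set $V=H^0(Z,\Omega_Z)^*$. The Albanese map $Z\to A=V/\Xi$ is an immersion, and we regard each tangent space $T_zZ$ as a subspace of $V$. Automorphisms of $Z$ act linearly on $V$.

\begin{defi}\label{def:rot}
An automorphism $g$ of $Z$ of finite order $r\ge2$ is a \emph{rotation} if the following holds for all $z\in Z$ and $0<j<r$: if $T_zZ$ contains an eigenvector of $g^j$, then $g^j$ fixes $z$ and acts on $T_zZ$ by the scalar $e^{2\pi ij/r}$.

Let $G\subset\mathrm{Aut}(Z)$ be finite, and let $\Pi$ be the group of all lifts of elements of $G$ to the universal cover $\widetilde Z$. We say that $(Z,G)$ is \emph{generated by rotations} if $\Pi$ is generated by elements which have a fixed point in $\widetilde Z$ and induce rotations of $Z$.
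\end{defi}

We will use two known results.

The first is the Lefschetz theorem of \cite[II.1.2 and II.5.1]{GM}. If $U$ is a connected quasi-projective manifold of dimension at least $3$ and $U\to\PP^l$ has finite fibres, then the preimage of a general hyperplane is connected and has the same fundamental group as $U$.

The second is Mohsen's theorem \cite{Moh}. A projective manifold of dimension at least $4s-1$, with a K\"ahler metric, contains $s$-dimensional smooth complete intersections of ample divisors on which the induced metric has negative holomorphic bisectional curvature. Apply it to the product of a given manifold with a projective space. It shows that for every projective group $\GG$ and every $s\ge2$, there is a negatively curved projective manifold $S$ of dimension $s$ with $\pi_1(S)\simeq\GG$.

\subsection{Statement of the result}
Fix an ample line bundle $\Theta$ on $A$ whose numerical class is $G$-invariant, and let $h$ be its class on $Z$. For a partition $I=(i_1,\dots,i_l)$ of $n$, write
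\begin{equation}\label{eq:psi}
\prod_{p=1}^l\Big(\sum_{j=0}^{i_p}c_{i_p-j}(\Omega_Z)\,x^j\Big)=\sum_{j=0}^n\Phi_{I,j}\,x^j,
\qquad \Psi_I(t):=\sum_{j=0}^n(j+1)\,(\Phi_{I,j}\cdot h^j)\,t^j .
\end{equation}
The polynomial $\Psi_I$ has nonnegative coefficients, since $\Omega_Z$ is globally generated. Its constant term is the Chern number $c_I(\Omega_Z)$, and its leading term is $(n+1)(h^n)t^n$ for every $I$.

\begin{theo}\label{thm:con}
Assume that $(Z,G)$ is generated by rotations. Let $\GG$ be a projective group and let $t\ge0$. There are negatively curved projective $n$-folds $X_l$ with $\pi_1(X_l)\simeq\GG$, and numbers $\lambda_l>0$, such that $c_I(\Omega_{X_l})/\lambda_l\to\Psi_I(t)$ for all $I$.
\end{theo}

\subsection{Proof of the Theorem}
The first two steps construct a family over $\PP^1$, the third polarizes it, and the last two cut out the manifolds $X_l$.

\medskip\noindent
\textbf{Step 1. An isotrivial family}

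\noindent
Choose generators $\tau_j$ of $\Pi$ as in Definition \ref{def:rot}, finite in number, with fixed points $\tilde z_j$. Since $\pi_1(Z)$ acts freely, $\tau_j$ has the same order $r_j$ in $\Pi$ and in $G$. After repeating each generator a large multiple of $r_j$ times, we may assume that $\prod\tau_j=1$ and that
\[\Delta=\big\la\,\delta_j\ \big|\ \delta_j^{r_j}=1,\ \textstyle\prod\delta_j=1\big\ra\]
is a Fuchsian group. We let it act on the upper half-plane $\mathbb H$ so that $\delta_j$ has derivative $e^{2\pi i/r_j}$ at its fixed point $\tilde c_j$. Sending $\delta_j$ to $\tau_j$ defines a surjection $\Delta\to\Pi$.

For $m\ge3$, set $A_m=V/m\Xi$ and $Z_m=Z\times_AA_m$. This is a connected \'etale cover of $Z$, and $K_m=\pi_1(Z_m)$ is normal in $\Pi$. The group $G_m=\Pi/K_m$ is an extension of $G$ by $\Xi/m\Xi$. It acts on $Z_m$ and on $A_m$, and the immersion $a:Z_m\to A_m$ is equivariant. It also acts on the curve $C=\mathbb H/\ker(\Delta\to G_m)$, with quotient $\PP^1$. Let $z_j\in Z_m$ and $c_j\in C$ be the images of $\tilde z_j$ and $\tilde c_j$. The nontrivial stabilizers on $C$ are the conjugates of $\mathrm{Stab}(c_j)=\la\tau_j\ra$.

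Let $\widehat W$ be the blow-up of $A_m\times C$ at the orbits of the points $(a(z_j),c_j)$, with exceptional divisor $E$. Each fibre over $C$ contains at most one centre. Let $\widehat Y$ be the blow-up of $Z_m\times C$ at the preimages of these centres. We obtain an equivariant immersion $\widehat Y\to\widehat W$, and a finite morphism
\[Y:=\widehat Y/G_m\longrightarrow W:=\widehat W/G_m\]
over $\PP^1$. The general fibre $F$ of $Y\to\PP^1$ is isomorphic to $Z_m$.

\begin{lemm}\label{lem:imm}
There is an open set $Y^\circ\subset Y$ with finite complement such that $Y^\circ$ is smooth and $Y^\circ\to W$ is locally a closed embedding.
\end{lemm}

\begin{proof}
Let $g\neq1$ belong to the stabilizer of $c\in C$, and suppose that $g$ fixes $a(z)$. Since $Z_m=Z\times_AA_m$, the definition of a rotation leaves two possibilities:
\begin{itemize}
\item[(a)] $g$ fixes $z$ and acts on $T_zZ_m\oplus T_cC$ by a scalar different from $1$;
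\item[(b)] $T_zZ_m$ contains no eigenvector of $g$.
\end{itemize}
In both cases $g$ fixes no nonzero vector of $T_zZ_m$, so there are finitely many such $z$. In particular $G_m$ acts freely on $Z_m\times C$ outside a finite set. By (a), the stabilizers act as reflections along the exceptional divisors of $\widehat Y$. Hence $Y$ has finitely many singular points.

If a point of $\widehat Y$ has the same stabilizer as its image in $\widehat W$, then $Y\to W$ is locally a closed embedding there, because taking invariants is exact. Outside the exceptional divisors, this condition fails at finitely many points. Consider a point $[u,s]\in\PP(T_zZ_m\oplus T_cC)$ of an exceptional divisor whose image is fixed by $g$. If $u\ne0$, then $u$ is an eigenvector of $g$, so (a) holds and $g$ fixes the point. This leaves one point on each exceptional divisor.
\end{proof}

\noindent
\textbf{Step 2. The group $\pi_1(Y^\circ)$ is finite}

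\noindent
The computation is of the kind used for quotients of products of curves, cf.\ \cite{BCGP}. The fibre product $\Pi\times_{G_m}\Delta$ acts on $\widetilde Z\times\mathbb H$, freely outside a discrete set, with quotient $(Z_m\times C)/G_m$. So it surjects onto $\pi_1(Y^\circ)$. A small loop around the exceptional divisor over $(z_j,c_j)$ represents $(\tau_j,\delta_j)^{\pm1}$, so these elements lie in the kernel.

The map $\Delta\to\Pi$ identifies the fibre product with $K_m\rtimes\Delta$, and the elements $(\tau_j,\delta_j)$ generate the factor $\Delta$. As $\Delta\to\Pi$ is onto, $\pi_1(Y^\circ)$ is a quotient of the finitely generated abelian group $K_m/[K_m,\Pi]$. Finally,
\[(K_m/[K_m,\Pi])\otimes\Q=H_1(K_m,\Q)_{G_m}=H_1(\Pi,\Q)=0,\]
because $\Pi$ is generated by torsion elements.

\medskip\noindent
\textbf{Step 3. A very ample class which is small on the fibres}

\begin{lemm}\label{lem:small}
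There is a constant $\kappa>0$, independent of $m$, and a very ample line bundle $M$ on $W$ whose class on $F\simeq Z_m$ is the pull-back of $(\kappa/m)h$.
\end{lemm}

\begin{proof}
Division by $m$ is an isomorphism $A_m\simeq A$. The pull-back $\mathscr L_0$ of $\Theta^{m}$ by this isomorphism is very ample. Its isomorphism class is invariant under the translations $\Xi/m\Xi$, by the theorem of the square. Numerically, it is $1/m$ times the pull-back of $\Theta$ by the covering $A_m\to A$. Let $\mathscr L$ be the tensor product of the transforms of $\mathscr L_0$ by representatives of $G$. It is very ample, its isomorphism class is $G_m$-invariant, and its class on $Z_m$ is the pull-back of $(|G|/m)h$.

A central extension of $G_m$ by $\C^*$ acts on $\mathscr L^2$, with weight $1$. Hence $G_m$ acts on the projective space of lines in $H^0(A_m,\mathscr L^2)$. By Tsen's theorem, the corresponding Severi--Brauer variety over $\C(\PP^1)$ has a point. In other words, there is an equivariant morphism from $C$ to this projective space. The central extension acts with weight $-1$ on the pull-back $\mathscr Q$ of $\OO(1)$. Therefore $\mathscr P=(\mathscr L^2\boxtimes\mathscr Q)(-E)$ is a $G_m$-linearized line bundle on $\widehat W$. It is very ample relative to $C$, since $\mathscr L$ is very ample and each fibre contains at most one centre.

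Set $R=\max r_j$ and $b=R\cdot R!$. The stabilizers act trivially on the fibres of $\mathscr P^b$, so $\mathscr P^b$ descends to $W$. We claim that it is very ample relative to $\PP^1$.

This is local on $\PP^1$, so we may replace $C$ by a disc and $G_m$ by a cyclic group of order at most $R$, acting diagonally on the coordinate of the disc and on a system of sections of $\mathscr P$ giving an embedding. The ring of invariants is generated over its degree zero part by monomials of degrees between $1$ and $R$ in the sections. A product of such generators of degree at least $b$ has a subproduct of degree exactly $R!$. So the $b$-th Veronese subring is generated in degree one, which proves the claim.

Twisting by a large multiple of a fibre gives $M$, with $\kappa=2b|G|$.
\end{proof}

\noindent
\textbf{Step 4. Cutting out a negatively curved manifold}

\noindent
Complete intersections in a product go back to Bogomolov as a source of ample cotangent bundles, cf.\ \cite{Deb}. They are also used in \cite{TU} to prescribe the fundamental group.

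Let $S$ be negatively curved, of dimension $s=2n$, with $\pi_1(S)\simeq\GG$. Let $H$ be very ample on $S$, and let $d,N\ge1$ be integers. Define $X\subset Y\times S$ by the pull-backs from $W\times S$ of
\[s\ \text{general members of } |M+H|\qquad\text{and one general member of } |dM+NF+H|.\]
Both systems are very ample on $W\times S$, so they immerse $Y^\circ\times S$ by Lemma \ref{lem:imm}. There are $s+1$ equations, so $X$ misses $(Y\setminus Y^\circ)\times S$. Thus $X$ is a projective manifold of dimension $n$. By the Lefschetz theorem, it is connected and $\pi_1(X)\simeq\pi_1(Y^\circ)\times\GG$.

The projection $X\to S$ fails to be an immersion only if some nonzero vector $(u,0)$, with $u\in TY^\circ$, is tangent to $X$. These directions form a variety of dimension $(n+1)+s+n=4n+1$. Each of them imposes two independent conditions on each equation, that is $4n+2$ conditions in all. So $X\to S$ is an immersion. Bisectional curvature decreases on complex submanifolds, hence $X$ is negatively curved.

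By Step 2, a finite \'etale cover of $X$ has fundamental group $\GG$. It is negatively curved and its Chern numbers are proportional to those of $X$.

\medskip\noindent
\textbf{Step 5. The Chern numbers}

\noindent
Replace $Y$ by a resolution which is an isomorphism over $Y^\circ$. Put $P=M+H$ and $P'=dM+H+NF$. Then $X$ has class $P^sP'$, and
\[c(\Omega_X)=\frac{c(\Omega_Y)\,c(\Omega_S)}{(1-P)^s(1-P')}\bigg|_X .\]
Since $F^2=0$, the number $c_I(\Omega_X)$ is an affine function of $N$. The coefficient of $N$ is obtained by differentiating with respect to $P'$ and restricting to $Z_m\times S$. Set $\ep=\kappa/m$. On $Z_m$, the classes $c(\Omega_Y)$, $M$ and $dM$ are the pull-backs of $c(\Omega_Z)$, $\ep h$ and $d\ep h$. Hence
\[\lim_{N\to\infty}\frac{c_I(\Omega_X)}{N\deg(Z_m/Z)}=R_I(\ep,d\ep),\]
where $R_I$ is a polynomial in two variables which depends neither on $m$ nor on $d$.

When the first variable vanishes, $P^s=H^s$ annihilates every other class of positive degree on $S$. Comparing with \eqref{eq:psi}, we find $R_I(0,t)=(H^s)\,\Psi_I(t)$. To conclude, let $m\to\infty$, choose $d$ so that $d\ep\to t$, and take $N$ large enough for each $m$. \qed

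\section{Eisenstein ball quotients}\label{sec:ball}

We return to the notation of \S\ref{sec:gen}. Until the proof of Theorem B, $n\ge2$ is arbitrary.

\subsection{Theta forms}
The form $\mathcal E(x,y)=(\la x,y\ra-\la y,x\ra)/\theta$ is symplectic and unimodular on the $\Z$-module $L$. For $z\in\B$, let $J_z$ be the complex structure on $L_\R$ equal to $i$ on $z^\perp$ and to $-i$ on $z$. Then $\mathcal A_z=(L_\R/L,J_z)$ is an abelian variety, principally polarized by $\mathcal E$. So is $\Lambda_\R/\Lambda$.

Fix a decomposition \eqref{eq:dec} and a Lagrangian splitting $\Lambda=\Lambda_1\oplus\Lambda_2$ over $\Z$. Then $L_1=\OO e\oplus\Lambda_1$ and $L_2=\OO f\oplus\Lambda_2$ are complementary Lagrangians of $L$. We represent points of $\B$ by vectors $z=te+w+f$, with $w\in\Lambda_\R$.

For $m\in L_{2,\R}$, let $\phi_m$ be the $J_z$-linear form on $L_\R$ which equals $\mathcal E(\cdot,m)$ on $L_1$, and set $Q_z(m)=-\phi_m(m)$. This is the period matrix of $\mathcal A_z$. We can write $\phi_m=\alpha_m+b_m\la z,\cdot\ra$, where $\alpha_m$ is $\C$-linear and $\alpha_m(z)=0$.

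To make this explicit, let $\beta$ be the symmetric $\C$-bilinear form on $\Lambda_\R$ which agrees with $\la\,,\ra$ on $\Lambda_1$, and let $\ell_\mu(w)=(\la w,\mu\ra-\beta(w,\mu))/\theta$. For $m=\lambda f+\mu$, evaluation on $L_1$ gives $b_m=-\lambda/\theta$ and
\begin{equation}\label{eq:expl}
\begin{aligned}
\alpha_m(dz)&=\frac{\bar\lambda}{\theta}\,dt+\frac\lambda\theta\,\beta(w,dw)+\ell_\mu(dw),\\
Q_z(m)&=\frac{2|\lambda|^2}{\theta}\,t+\frac{\lambda^2}{\theta}\,\beta(w,w)+2\lambda\,\ell_\mu(w)-\ell_\mu(\mu).
\end{aligned}
\end{equation}

Let $k\ge6$ be even, and let $\mathcal H_k$ be the Hermitian space of functions on $k^{-1}L_2/L_2$. We define an $\mathcal H_k$-valued holomorphic $1$-form $\eta_k$ on $\B$ by
\[\eta_k(a)=\sum_{m\in a+L_2}\alpha_m(dz)\,e^{\pi ikQ_z(m)} .\]
For $y=y_1+y_2\in L_1\oplus L_2$, let $U(y)$ be the unitary operator
\[(U(y)v)(a)=e^{2\pi i\mathcal E(y_1,a)}\,v(a-y_2/k)\]
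of $\mathcal H_k$. These operators form the irreducible Heisenberg representation of $L/kL$.

\begin{lemm}\label{lem:theta}
\begin{enumerate}
\item[$(i)$] For $\gamma\in\Gamma$ one has $\gamma^*\eta_k=M_k(\gamma)\eta_k$, where $M_k(\gamma)$ is unitary and conjugates $U(y)$ to a multiple of $U(\gamma y)$. Another choice of decompositions changes $\eta_k$ by a constant multiple of a unitary operator which intertwines the $U(y)$ up to scalars.
\item[$(ii)$] The form $\eta_k$ is invariant under a congruence subgroup of $\Gamma$.
\item[$(iii)$] The form $\eta_k$ vanishes on no nonzero tangent vector.
\end{enumerate}
\end{lemm}

\begin{proof}
The series $\sum_{m\in a+L_2}e^{\pi ikQ_z(m)+2\pi ik\phi_m(x)}$ are the theta functions of level $k$ on $\mathcal A_z$, and translation by $y/k$ acts on them through $U(y)$. Up to a constant, $\eta_k$ is their derivative at the origin in the direction $dz\in L_\R/z\simeq z^\perp$. They embed $\mathcal A_z$, which gives $(iii)$.

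Let $\mathbb E$ be the Hodge bundle, framed by the forms $\phi_m$. By the theta transformation formula \cite{Igu}, the gradients at the origin form a section of $\mathcal H_k\otimes\mathbb E\otimes(\det\mathbb E)^{1/2}$. Under $\mathrm{Sp}(L)$, it transforms by unitary operators which normalize the $U(y)$ as stated.

If $\mathscr T$ is the tautological line bundle on $\B$, the decomposition of $\phi_m$ gives $\mathbb E=(L_\R/\mathscr T)^*\oplus\mathscr T$. Thus $\det\mathbb E\simeq\mathscr T^2$, equivariantly up to the character $\det$. By \eqref{eq:expl}, the matrix expressing the $\phi_m$ in terms of $dt$, $dw$ and $\la z,\cdot\ra$ is block triangular with constant diagonal blocks. So our frame of $\det\mathbb E$ is a constant multiple of $z\otimes z$. Therefore $\eta_k$ is, up to a constant, the component of the gradient in $(L_\R/\mathscr T)^*\otimes\mathscr T=\Omega_\B$. This gives $(i)$.

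The same computation applies to the real metaplectic group. It shows that the $1$-form $m\mapsto\alpha_m(dz)e^{\pi ikQ_z(m)}$, with values in Schwartz functions, is equivariant for the Weil representation of $SU(n,1)$ up to a character, which is necessarily trivial. Now $\eta_k(a)$ is obtained by applying the adelic theta distribution to the product of this form with the characteristic function of $a+L_2\otimes\widehat\Z$. By \cite[Prop.~3.1.1]{GR}, the adelic metaplectic cover has a continuous splitting over the unitary group which is compatible with the canonical splitting over rational points. Rational points fix the theta distribution, and the characteristic function has an open stabilizer. This gives $(ii)$, cf.\ also \cite{Shi}.
\end{proof}

Let $\Gamma(k)$ be the principal congruence subgroup of level $k$. By $(ii)$, we can choose integers $k_1=6^8<k_2<\cdots$, each dividing the next, such that the normal subgroups
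\[\Gamma_i:=\{\gamma\in\Gamma(k_i)\ :\ \gamma^*\eta_{k_i}=\eta_{k_i}\}\]
satisfy $\Gamma(k_{i+1})\subset\Gamma_i$. They are torsion free, with unipotent cusp stabilizers. Let $Z_i$ be the toroidal compactification of $\B/\Gamma_i$ \cite{AMRT}. It is a projective manifold, and its boundary $D_i$ is a disjoint union of abelian varieties. The group $G_i=\Gamma/\OO^*\Gamma_i$ acts on it.

\begin{lemm}\label{lem:gg}
The form $\eta_{k_i}$ extends holomorphically to $Z_i$, and its components generate $\Omega_{Z_i}$.
\end{lemm}

\begin{proof}
Set $k=k_i$ and work at an arbitrary cusp $e$. Put $q=e^{2\pi t/(k\sqrt3)}$ and $\lambda=\sigma/k$, with $\sigma\in\OO$. By \eqref{eq:expl}, $e^{\pi ikQ_z(m)}$ depends on $t$ through the factor $q^{|\sigma|^2}$. The central translations in $\Gamma(k)$ are $t\mapsto t+c$ with $c\in k\theta\Z$. They fix $\eta_k$, so they lie in $\Gamma_i$. Hence $(w,q)$ are local coordinates on $Z_i$ along the boundary $q=0$.

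The term in $dq/q$ occurs only when $\sigma\ne0$, so $\eta_k$ is holomorphic. Decompose $\mathcal H_k$ according to $\sigma\in\OO/k\OO$. At $q=0$, only the components with $\sigma\in\{0\}\cup\OO^*$ survive. As functions of $a\in k^{-1}\Lambda_2/\Lambda_2$ they are, up to nonzero factors independent of $a$,
\begin{equation}\label{eq:bdry}
\sum_{\mu\in a+\Lambda_2}\ell_\mu(dw)\,e^{-\pi ik\ell_\mu(\mu)}\quad(\sigma=0),\qquad
\sum_{\mu\in a+\Lambda_2}e^{2\pi i\sigma\ell_\mu(w)-\pi ik\ell_\mu(\mu)}\,dq\quad(\sigma\in\OO^*).
\end{equation}
These are the derivatives at the origin, and the values at $\sigma w/k$, of the theta functions of level $k$ on $\Lambda_\R/\Lambda$. As these functions define an embedding, no nonzero tangent vector at the boundary is annihilated. In the interior, apply Lemma \ref{lem:theta}$(iii)$.
\end{proof}

\subsection{Symmetries of theta vectors}
For $v\in\mathcal H_k\setminus\{0\}$ and $y\in L$, set
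\[\mathcal D_v(y)=\min_{|c|=1}\frac{|U(y)v-cv|}{|v|},\qquad\text{so that}\qquad \mathcal D_v(y)^2=2-2\,\frac{|\la U(y)v,v\ra|}{|v|^2}.\]
This function is subadditive. If $v$ is an eigenvector of $M_k(\gamma)$, then
\begin{equation}\label{eq:inv}
\mathcal D_v(\gamma y)=\mathcal D_v(y)\qquad\text{for all } y\in L.
\end{equation}
For a Schwartz function $\psi$ on $L_{2,\R}$, define $v_k(\psi)\in\mathcal H_k$ by $a\mapsto\sum_{m\in a+L_2}\psi(\sqrt k\,m)$. For $x=x_1+x_2\in L_\R$, put
\[(U_\infty(x)\psi)(m)=e^{2\pi i\mathcal E(x_1,m)}\psi(m-x_2),\qquad \chi_\psi(x)=\la U_\infty(x)\psi,\psi\ra_{L^2},\]
where $L_2$ has covolume one. Fix a Euclidean norm on $L_\R$, and let $\|y\|_k$ be the distance from $y$ to $kL$. All of this, and the next lemma, apply equally to $\Lambda$ in place of $L$.

\begin{lemm}\label{lem:loc}
Let $\psi$ range over a compact set of nonzero Schwartz functions. There is $C>0$ such that, for all large $k$, the vector $v=v_k(\psi)$ is nonzero and:
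\begin{enumerate}
\item[$(i)$] $|U(y)v-v|\le Ck^{-1/2}|v|$ for $y$ in a fixed $\Z$-basis of $L$;
\item[$(ii)$] $\mathcal D_v(y)\ge C^{-1}\min(1,k^{-1/2}\|y\|_k)$ for all $y\in L$;
\item[$(iii)$] $\mathcal D_v(y)^2=2-2|\chi_\psi(y/\sqrt k)|/\chi_\psi(0)+O(k^{-2})$ whenever $|y|=\|y\|_k$.
\end{enumerate}
\end{lemm}

\begin{proof}
One has $U(y)v_k(\psi)=v_k(U_\infty(y/\sqrt k)\psi)$. If $g$ is the rank of $L_2$, Poisson summation gives
\[\la v_k(\psi'),v_k(\psi)\ra=k^{g/2}\sum_{l\in L}\la U_\infty(\sqrt k\,l)\psi',\psi\ra_{L^2}.\]
Hence $k^{-g/2}\la U(y)v,v\ra$ is the sum of the numbers $\chi_\psi(y'/\sqrt k)$, $y'\in y+kL$, multiplied by phases. As $\chi_\psi$ is a Schwartz function, all terms but a shortest one contribute $O(k^{-2})$ together. This proves that $v\ne0$, as well as $(iii)$. For fixed $y$, the functions $\sqrt k\,(U_\infty(y/\sqrt k)\psi-\psi)$ are bounded in the Schwartz space, so the same formula gives $(i)$.

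For $x\ne0$, neither $U_\infty(x)$ nor the derivative of $U_\infty$ at $0$ in the direction $x$ has an eigenvector in $L^2$. So $|\chi_\psi|$ attains its maximum only at $0$, and this maximum is nondegenerate. By compactness, $|\chi_\psi(x)|\le\chi_\psi(0)(1-c\min(1,|x|^2))$ with $c>0$ uniform. Thus $(iii)$ implies $(ii)$.
\end{proof}

The next lemma rests on the fact that $-1$ is not a norm modulo $3$.

\begin{lemm}\label{lem:sign}
Fix a decomposition \eqref{eq:dec} and $C>0$. Let $\Lambda'$ be $L$ or $\Lambda$, and let $k$ be a sufficiently large multiple of $6^8$. Let $\gamma$ be a point reflection with eigenvalue $\xi$. If $\Lambda'=\Lambda$, assume that $\la\gamma y,e\ra\equiv0\bmod k$ for all $y\in L\cap e^\perp$. Suppose that the $\Lambda'$-component of $\gamma|_{\Lambda'}$ is congruent modulo $k$ to a $\Z$-linear endomorphism $\gamma'$ of $\Lambda'$ of norm at most $C$.

Then $\Lambda'=L$, and $\gamma'$ is a point reflection with eigenvalue $\xi$.
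\end{lemm}

\begin{proof}
Modulo $k$, the map $\gamma'$ is $\OO$-linear and isometric, and the $2\times2$ minors of $\gamma'-1$ vanish. As $\gamma'$ is bounded and $k$ is large, these identities hold exactly.

Let $\gamma$ be the reflection in $r$, of norm $\nu\in\{-1,-2\}$, and let $r_0$ be the $\Lambda'$-component of $r$. We have $\la r_0,r_0\ra\equiv\nu\bmod 36$. This is clear if $\Lambda'=L$. Otherwise $\la\gamma e,e\ra=(\xi-1)|\la e,r\ra|^2/\nu$ is divisible by $k$, so $36$ divides $\la e,r\ra$, since neither $2$ nor $3$ splits in $\OO$. In particular $r_0$ is nonzero modulo $2$ and modulo $\theta$.

The unit $\det\gamma'=1+\mathrm{tr}(\gamma'-1)$ is therefore congruent to $\xi$ modulo $18$, hence equal to $\xi$. So $\gamma'$ is the reflection with eigenvalue $\xi$ in a primitive vector $r'\in\Lambda'$, of norm $\nu'\in\{\pm1,\pm2\}$. Computing $\la(\gamma'-1)x,x\ra$ in two ways gives
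\[|\la x,r'\ra|^2/\nu'\equiv|\la x,r_0\ra|^2/\nu \pmod 6\qquad(x\in\Lambda').\]
Since $\Lambda'$ is unimodular, comparing denominators gives $|\nu'|=|\nu|$. Elements of $\OO$ prime to $\theta$ have norm $1$ modulo $3$, so also $\nu'\equiv\nu\bmod3$. Hence $\nu'=\nu<0$, which is impossible in $\Lambda$.
\end{proof}

\subsection{The result}
Set $V_i=H^0(Z_i,\Omega_{Z_i})^*$.

\begin{prop}\label{prop:rot}
The following holds for all large $i$. Let $\gamma$ be a point reflection with eigenvalue $\xi$, and let $z\in Z_i$. If $T_zZ_i\subset V_i$ contains an eigenvector of $\gamma$, then $\gamma$ fixes $z$ and acts on $T_zZ_i$ by $\xi^{-1}$.
\end{prop}

\begin{proof}
Let $u\in T_zZ_i$ be an eigenvector of $\gamma$, and set $k=k_i$. The value $v\in\mathcal H_k$ of $\eta_k$ on $u$ is nonzero by Lemma \ref{lem:gg}. It is an eigenvector of $M_k(\gamma)$, so \eqref{eq:inv} holds. Note that the statement is invariant under conjugation by $\Gamma$.

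\medskip\noindent
\textbf{Step 1. The boundary}

\noindent
We show that $z\notin D_i$ when $i$ is large. Otherwise, after conjugation, $z$ lies over one of finitely many cusps, and its coordinate $w$ lies in a bounded set independent of $i$. By \eqref{eq:bdry}, the nonzero components $v_\sigma$ of $v$ have $\sigma\in\{0\}\cup\OO^*$. Each is a multiple of some $v_k(\psi)$, with $\psi$ in a fixed compact set of nonzero Schwartz functions on $\Lambda_{2,\R}$.

For $y\in\Lambda$, the operator $U(y)$ acts on each $v_\sigma$ separately. The operators $U(e)$ and $U(\om e)$ multiply $v_\sigma$ by $1+O(1/k)$. By Lemma \ref{lem:loc}$(i)$ and \eqref{eq:inv}, we get $\mathcal D_v(\gamma y)=O(k^{-1/2})$ for $y$ in a fixed basis of $\OO e\oplus\Lambda$.

Write $\gamma y=(a,y',b)$. The operator $U(\gamma y)$ shifts $\sigma$ by $b$. By subadditivity, neither $U(\gamma y)v$ nor $U(3\gamma y)v$ is orthogonal to $v$. So $b$ and $3b$ are both congruent modulo $k$ to elements of absolute value at most $2$, which forces $b\equiv0\bmod k$. Then $U(\gamma y)$ acts on each $v_\sigma$ as $U(y')$ up to a phase, and Lemma \ref{lem:loc}$(ii)$ shows that $\|y'\|_k$ is bounded. This contradicts Lemma \ref{lem:sign} for $\Lambda'=\Lambda$.

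\medskip\noindent
\textbf{Step 2. A fixed interior point}

\noindent
Fix $z\in\B$. We show that for $i\ge i(z)$, the existence of an eigenvector $u$ at the image of $z$ implies that $\gamma\in\Gamma_i\gamma'$, where $\gamma'$ is a point reflection with centre $z$ and eigenvalue $\xi$.

Normalize $u\in T_z\B$ to have length one. Then $v$ is a multiple of $v_k(\psi_u)$, where $\psi_u(m)=\alpha_m(dz(u))e^{\pi iQ_z(m)}$. These functions form a compact set. By Lemma \ref{lem:loc} and \eqref{eq:inv}, $\|\gamma y\|_k$ is bounded for $y$ in a basis of $L$. By Lemma \ref{lem:sign}, $\gamma$ is congruent modulo $k$ to a point reflection $\gamma'$ with eigenvalue $\xi$, taken from a finite set which depends only on $z$.

Suppose that some $\gamma'$ occurs for infinitely many $i$, and let $u_\infty$ be a limit of the corresponding vectors. Letting $y/\sqrt k$ converge to $x\in L_\R$ in \eqref{eq:inv} and Lemma \ref{lem:loc}$(iii)$, we find that $|\chi_{\psi_{u_\infty}}|$ is $\gamma'$-invariant. This function is the absolute value of a Gaussian integral, and has the form $|P(x)|e^{-\pi \mathcal E(J_zx,x)/2}$ with $P$ a nonzero polynomial. Hence $\gamma'$ preserves $\mathcal E(J_zx,x)$. It therefore commutes with $J_z$ and fixes $z$. So for large $i$, the reflection $\gamma'$ has centre $z$.

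Now $u$ is an eigenvector of $\gamma'$ too, hence of $\delta=\gamma\gamma'^{-1}\in\Gamma(k_i)\subset\Gamma_{i-1}$. The eigenvalue for $\delta$ is $1$, because $\delta$ fixes $\eta_{k_{i-1}}$, which does not vanish on $u$. The operator $M_k(\delta)$ commutes with all $U(y)$ up to scalars, so it is a multiple of some $U(y_0)$. It fixes $v$, so $\mathcal D_v(y_0)=0$, and $y_0\in kL$ by Lemma \ref{lem:loc}$(ii)$. Thus $M_k(\delta)$ is a scalar, necessarily $1$, and $\delta\in\Gamma_i$.

\medskip\noindent
\textbf{Step 3. Uniformity}

\noindent
Let $\Sigma_i\subset\B/\Gamma_1$ be the image of the set of points of $\B/\Gamma_i$ whose tangent space contains an eigenvector of some point reflection acting on $V_i$. It is Zariski closed, as $G_i$ is finite. The maps $V_{i+1}\to V_i$ are equivariant and injective on interior tangent spaces, so $\Sigma_{i+1}\subset\Sigma_i$. The sequence is therefore stationary. By Step 2, its limit consists of images of centres of point reflections. It is countable and Zariski closed, hence finite. It now suffices to take $i$ larger than $i(z)$ for one lift $z$ of each of its points.
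\end{proof}

\begin{proof}[Proof of Theorem B]
Discard the first terms of the sequence $(Z_i,G_i)$. By Lemma \ref{lem:gg}, $\Omega_{Z_i}$ is globally generated. By Proposition \ref{prop:rot}, a point reflection with eigenvalue $e^{-2\pi i/r}$ induces a rotation of order $r$, and every point reflection is a power of such a one. Since $\Gamma_i\to\pi_1(Z_i)$ is onto, the group $\Pi$ of Definition \ref{def:rot} is a quotient of $\Gamma$, and the map $\B\to\widetilde Z_i$ is equivariant. By Proposition \ref{prop:gen}, $(Z_i,G_i)$ is generated by rotations.

By Mumford's proportionality theorem \cite{Mum}, the Chern numbers of $\Omega_{Z_i}(\log D_i)$ are positive and proportional to those of the cotangent bundle of a compact ball quotient. The restriction of this bundle to $D_i$ is an extension of trivial bundles, and $c(\Omega_{Z_i})=c(\Omega_{Z_i}(\log D_i))(1-D_i)$. So the two bundles have the same Chern numbers, except for
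\[K_{Z_i}^n=(K_{Z_i}+D_i)^n+(-D_i)^n .\]
The finite map $Z_i\to Z_1$ has ramification index $k_i/k_1$ along the boundary and is \'etale elsewhere. Hence
\[\frac{D_i^n}{(K_{Z_i}+D_i)^n}=\Big(\frac{k_1}{k_i}\Big)^n\frac{D_1^n}{(K_{Z_1}+D_1)^n}\longrightarrow0 .\qedhere\]
\end{proof}

\section{Density of the Chern ratios}\label{sec:end}

\begin{proof}[Proof of Theorem A]
We recalled in the introduction that $1<\rho(X)\le2(n+1)/n$ for every negatively curved $X$. Conversely, apply Theorem \ref{thm:con} to a pair $(Z_i,G_i)$ given by Theorem B, with $i$ so large that all Chern numbers of $\Omega_{Z_i}$ are positive. The polynomials $\Psi_I$ are then positive on $[0,\infty)$. Every value of
\[t\longmapsto\Psi_{(1,\dots,1)}(t)\big/\Psi_{(2,1,\dots,1)}(t)\]
lies in the closure of our set of ratios. This function is continuous, equals $\rho(Z_i)$ at $t=0$, and tends to $1$ at infinity. So the closure contains $[1,\rho(Z_i)]$, and $\rho(Z_i)\to2(n+1)/n$. This proves the first item. The second follows from the case $t=0$ by a diagonal argument.
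\end{proof}

For the K\"ahler--Einstein metric with $\mathrm{Ric}\,\om=-\om$, the Chern--Weil formula expresses the average of the squared norm of the Bochner tensor as a dimensional constant times $2(n+1)/\rho(X)-n$. This tensor measures the deviation from constant holomorphic sectional curvature. Theorem A thus gives:

\begin{coro}
For $2\le n\le6$ and every $\ep>0$, there is a simply connected negatively curved projective $n$-fold whose K\"ahler--Einstein metric has Bochner tensor of mean square less than $\ep$.
\end{coro}

\begin{rema}\label{rem:dim}
Two limitations should be pointed out.

$\cdot$ The hypothesis $n\le6$ is used only in the covering estimate in the proof of Proposition \ref{prop:gen}. Theorems A and B hold, with the same proofs, in every dimension in which $\Gamma$ is generated by point reflections. We have not established this property for $n\ge7$.

$\cdot$ The negatively curved metric on $X$ is the one induced from $S$. We do not claim that the K\"ahler--Einstein metric itself has negative bisectional curvature.
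\end{rema}

\end{document}
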